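# Topological cyclic homology and polynomial functors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spaces $\Omega^\infty\mathrm{TR}$ and $\Omega^\infty\mathrm{TC}$ are coherently functorial in polynomial functors, and that the cyclotomic trace is natural for such functors. The result is integral and holds in every polynomial degree. It applies to all stable ∞-categories whose THH is bounded below. The method is to exhibit TR, with its circle action and Frobenius maps, as the Taylor series of the unstable cyclic bar construction.

## 1. Introduction

Dotto, Moi and Patchkoria [DMP] proved that the Witt vectors $W(A)=\pi_0\mathrm{TR}(A)$ of a commutative ring are functorial in multiplicative polynomial laws. They remark that $K$-theory is functorial in polynomial *functors*, and that the relation between the two notions is unclear.

Behind this lies a basic question about trace methods. Algebraic $K$-theory carries exterior powers, multiplicative norms and other non-additive operations. Do these exist on TC, and does the cyclotomic trace preserve them? We answer yes, for all polynomial functors at once.

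### Previously known results

* Barwick, Glasman, Mathew and Nikolaus [BGMN] made the $K$-theory space functorial in polynomial functors. This extends work of Dold and Joukhovitski on $K_0$.
* On the trace side, [DMP] treats $\pi_0\mathrm{TR}$ of commutative rings and polynomial laws, with applications to $\mathbb Z/2$-norms at odd primes.
* Particular operations were known. Examples are the norms on Witt vectors (Brun, Angeltveit) and the Adams operations on TC (Angeltveit–Blumberg–Gerhardt–Hill–Lawson–Mandell). In characteristic zero, the Chern character is compatible with $\lambda$-operations (Cathelineau, Cortiñas–Haesemeyer–Weibel).
* Lindenstrauss and McCarthy [LM] identified the Taylor tower of the $K$-theory of parametrized endomorphisms with TR with coefficients. Harpaz, Nikolaus and Saunier [HNS] develop this viewpoint for stable ∞-categories.

To my knowledge, polynomial functoriality of the spaces TR and TC, and of the trace, has not been proved before.

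### Results

"Category" means ∞-category, and $\mathcal S$ is the category of spaces. Let $\mathrm{Cat}^{\rm poly}$ consist of the small idempotent complete stable categories and the *polynomial* functors, meaning those that are $d$-excisive for some $d$. They need not preserve zero. Let $\mathrm{Cat}^{\rm ex}$ be the subcategory of exact functors.

Call $\mathcal C$ *bounded* if $\mathrm{THH}(\mathcal C)$ is bounded below. Perfect complexes over any ring, connective ring spectrum, or quasi-compact quasi-separated scheme are examples.

We use the integral TC of [NS]. For a cyclotomic spectrum $X$, put
$$
\mathrm{TR}^{\le n}(X)=\mathrm{Eq}\Big(\prod_{k\le n}X^{hC_k}\rightrightarrows\prod_{p\text{ prime},\ pk\le n}(X^{tC_p})^{hC_k}\Big),\qquad \mathrm{TR}=\lim_n\mathrm{TR}^{\le n}. \tag{1}
$$
The two maps are the cyclotomic Frobenius and the canonical map. For bounded below $X$ this is the classical big TR [Mc].

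Write $K(\mathcal C)$ for the $K$-theory space. Write $B\mathcal C$ for the cyclic bar construction of the underlying category of $\mathcal C$. It is a space, and it is functorial in all functors.

**Theorem A.** *There are functors $\mathbf{TC},\mathbf{TR}:\mathrm{Cat}^{\rm poly}\to\mathcal S$ and natural transformations*
$$K\longrightarrow \mathbf{TC}\longrightarrow\mathbf{TR}\xleftarrow{\ \chi\ }B$$
*with the following properties.*

1. *On bounded categories and exact functors, $K\to\mathbf{TC}\to\mathbf{TR}$ is naturally equivalent to the usual sequence $K\to\Omega^\infty\mathrm{TC}\to\Omega^\infty\mathrm{TR}$, whose first map is the cyclotomic trace.*
2. *The circle action and the Frobenius maps of $\mathbf{TR}$ are coherently natural in polynomial functors. Their joint homotopy fixed points are $\mathbf{TC}$.*
3. *Let $F:\mathcal C\to\mathcal D$ be a $d$-excisive functor of bounded categories, with $d\ge1$. Then $\mathbf{TR}(F)$ is the limit of maps*
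$$\Omega^\infty\mathrm{TR}^{\le dn}(\mathcal C)\longrightarrow\Omega^\infty\mathrm{TR}^{\le n}(\mathcal D)$$
*that send $\chi(f)$ to $\chi(Ff)$ for every endomorphism $f$. The index $dn$ is optimal.*

For unbounded categories the functors are still defined, but I do not claim that they agree with those of [NS].

Section 8 deduces operations on Witt vectors of arbitrary rings, $\lambda$-operations on TC, and multiplicative norms on TC. It also shows that the direct extension of [DMP] from $\pi_0$ to spaces is false, so one cannot use polynomial laws in place of polynomial functors.

The identification with TR rests on the following analogue of the theorem of [LM]. We prove it directly, without $K$-theory.

**Theorem B.** *For a $\mathcal C$-bimodule $M$, let $G_{\mathcal C}(M)=\int^{x\in\mathcal C}\Omega^\infty M(x,x)$. If $\mathrm{THH}(\mathcal C;M^{\circ k})$ is bounded below for $k\le n$, then the $n$-th Goodwillie approximation satisfies*
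$$(P_nG_{\mathcal C})(M)\simeq\Omega^\infty\mathrm{TR}^{\le n}(\mathcal C;M).$$

Several tools are borrowed. Cyclic diagrams of bimodules come from the trace theories of Kaledin and Nikolaus. Constructing the cyclotomic Frobenius by linearizing a diagonal is an idea of Nikolaus. The epicyclic formalism goes back to Goodwillie, and we use it as in [AMR, Mc]. Our degree bookkeeping resembles the filtered comonads of [DMP].

## 2. Three lemmas of calculus

We use the following facts from [G] and [HA, §6.1]. The functors have stable source and take values in spaces or spectra.

**(C1)** The universal $n$-excisive approximation $P_n$ commutes with finite limits and with precomposition by exact functors. Applying it in each variable gives the universal approximation that is $n$-excisive in each variable.

**(C2)** If a functor is $n_i$-excisive in its $i$-th variable, then its diagonal is $(\sum n_i)$-excisive.

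**(C3)** If $E$ is reduced and space-valued, then $P_kE$ is the fibre of a map
$$P_{k-1}E(a)\to\Omega^\infty\big(L_k(a,\dots,a)_{h\Sigma_k}\big),$$
where $L_k$ is spectrum-valued and exact in each variable.

**(C4)** For spectrum-valued $f$, let $\partial_mf$ be the *multilinearization* of $f(a_1\oplus\dots\oplus a_m)$, that is, the universal functor under it that is exact in each variable. In terms of cross effects,
$$\partial_mf(a_1,\dots,a_m)=\operatorname*{colim}_r\Sigma^{-mr}\mathrm{cr}_mf(\Sigma^ra_1,\dots,\Sigma^ra_m).$$
The operation $\partial_m$ preserves colimits. A map of reduced functors that is an equivalence on $\partial_1,\dots,\partial_n$ is a $P_n$-equivalence. We write $\partial_I$ when the variables are indexed by a set $I$.

**Lemma 2.1.** *Let $f:\mathcal A\to\mathcal A'$ be a $d$-excisive functor of stable categories, and let $E:\mathcal A'\to\mathcal S$ be $n$-excisive. Then $Ef$ is $nd$-excisive.*

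*Proof.* A cube of spaces over $E(0)$ is cartesian if and only if it is so over each point. Passing to the fibres of $E\to E(0)$, we may assume that $E$ is reduced. By (C2), $L_k(fa,\dots,fa)$ is $kd$-excisive. So are its homotopy orbits, since it is spectrum-valued. Now induct using (C3). ∎

By Yoneda, the same holds when $E$ has stable target.

**Lemma 2.2.** *Let $g\to g'$ be a map of reduced space-valued functors. If $\Sigma^\infty g\to\Sigma^\infty g'$ is a $P_n$-equivalence, then so is $g\to g'$.*

*Proof.* It suffices to show that $\mathrm{Nat}_*(g',E)\to\mathrm{Nat}_*(g,E)$ is an equivalence for every reduced $n$-excisive $E$. For $E=\Omega^\infty e$ with $e$ an $n$-excisive functor to spectra, this follows by adjunction. By (C3), every $E$ is obtained from such functors by taking finitely many fibres. ∎

The next lemma supplies the coherences in Theorem A. Let $\mathcal X\to\mathcal B$ be a functor. Assume that for each $\beta:a\to b$ and $x\in\mathcal X_a$, the functor $y\mapsto\mathrm{Map}_\beta(x,y)$ on $\mathcal X_b$ is corepresented by an object $\beta_!x$.

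Suppose that on each fibre we are given a class of *good* functors, to spaces or to spectra, defined by requiring certain diagrams to become limit diagrams. Call a functor on $\mathcal X$ good if it is good on every fibre.

**Lemma 2.3.** *Assume that precomposition with each $\beta_!$ preserves good functors. Then every functor $f$ on $\mathcal X$ has a universal map to a good functor. A map $f\to f'$ is universal if and only if it is universal on every fibre.*

*Proof.* Enlarge the universe so that $\mathcal X$ is small. The good functors are the local objects for a set of maps, so a universal map $f\to Lf$ exists.

Let $i:\mathcal X_b\to\mathcal X$ be a fibre, and let $E$ be good on $\mathcal X_b$. For $x\in\mathcal X_a$ we have
$$\mathrm{Map}(x,iy)=\operatorname*{colim}_{\beta\in\mathrm{Map}(a,b)}\mathrm{Map}(\beta_!x,y).$$
Hence the right Kan extension of $E$ satisfies
$$(i_*E)|_{\mathcal X_a}=\lim_{\beta\in\mathrm{Map}(a,b)}E\circ\beta_!.$$
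So $i_*E$ is good, and
$$\mathrm{Nat}(i^*Lf,E)=\mathrm{Nat}(Lf,i_*E)=\mathrm{Nat}(f,i_*E)=\mathrm{Nat}(i^*f,E).$$
Thus $f\to Lf$ is universal on each fibre. If $f\to f'$ is also universal on each fibre, then $Lf\to f'$ is an equivalence on each fibre. ∎

In our applications, the fibrewise formulas show that all values remain small.

## 3. Bimodules

Let $\mathrm{Bim}(\mathcal C,\mathcal D)$ be the category of functors $\mathcal C^{op}\times\mathcal D\to\mathrm{Sp}$ that are exact in each variable. It is stable and presentable. It is generated under colimits by the bimodules $\hom(-,a)\otimes\hom(b,-)$, where $\hom$ denotes the mapping spectrum.

Applying $\Omega^\infty$ identifies bimodules with the space-valued functors that are left exact in each variable. This identification respects composition. If $M\circ N$ is the relative tensor product, then
$$\int^y\Omega^\infty M(x,y)\times\Omega^\infty N(y,z)\simeq\Omega^\infty(M\circ N)(x,z). \tag{2}$$
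Indeed, $N(-,z)$ is a filtered colimit of functors $\hom(-,y_i)$, and both sides are $\operatorname{colim}_i\Omega^\infty M(x,y_i)$.

The following lemma is where polynomiality is used.

**Lemma 3.1.** *Let $F:\mathcal C\to\mathcal C'$ be any functor, and let $F':\mathcal D\to\mathcal D'$ be $d$-excisive. Define $F_!:\mathrm{Bim}(\mathcal C,\mathcal D)\to\mathrm{Bim}(\mathcal C',\mathcal D')$ by*
$$\mathrm{Map}(F_!M,N)=\mathrm{Nat}\big(\Omega^\infty M,\ \Omega^\infty N(F-,F'-)\big).$$
*Then $F_!$ is $d$-excisive. It is exact if $F'$ is exact.*

*Proof.* The right side is accessible and preserves limits in $N$, so $F_!M$ exists. By the end formula in the first variable, $\hom(F_!M,N)$ is a limit of spectra of the form
$$\hat e(M(x,-)),\qquad\text{where}\quad \hat e(m)=\hom(\Sigma^\infty_+\Omega^\infty m,e),\quad e=N(Fx',F'-).$$
Each $e:\mathcal D\to\mathrm{Sp}$ is $d$-excisive.

The contravariant functor $\hat e$ on $\mathrm{Fun}^{\rm ex}(\mathcal D,\mathrm{Sp})=\mathrm{Ind}(\mathcal D^{op})$ extends $e$ and takes filtered colimits to limits. A strongly cocartesian cube is determined by the edges at its initial vertex. So any such cube in $\mathrm{Ind}(\mathcal D^{op})$ is a filtered colimit of such cubes in $\mathcal D^{op}$. By stability, these are also strongly cocartesian in $\mathcal D$.

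It follows that $\hat e$, and hence $\hom(F_!-,N)$, takes strongly cocartesian $(d+1)$-cubes to cartesian cubes. This holds for all $N$, so $F_!$ is $d$-excisive. If $F'$ is exact, then also $\hat e(0)=e(0)=0$, so $F_!0=0$. ∎

Next comes a homotopical form of the theorem that multilinear invariants of matrices are products of traces.

**Lemma 3.2.** *For $M_1,\dots,M_m\in\mathrm{Bim}(\mathcal C,\mathcal C)$, the diagonal $\mathcal C\to\mathcal C^m$ induces an equivalence*
$$\int^{x}\bigotimes_iM_i(x,x)\xrightarrow{\ \simeq\ }\bigoplus_{\sigma\in\Sigma_m}\int^{x_1,\dots,x_m}\bigotimes_iM_i(x_i,x_{\sigma i}).$$

*Proof.* Both sides preserve colimits in each $M_i$. So we may take $M_i=\hom(-,a_i)\otimes\hom(b_i,-)$.

As a functor of $b\in\mathcal C^{op}$, the spectrum $\hom(b,x)$ is the linearization of $\Sigma^\infty_+\mathrm{Map}(b,x)$. We can therefore compute both sides by substituting $\Sigma^\infty_+\mathrm{Map}(b_i,-)$ for $\hom(b_i,-)$, applying Yoneda, and multilinearizing in the $b_i$.

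The $\sigma$-term on the right becomes $\bigotimes_i\hom(b_i,a_{\sigma i})$. On the left, $\prod_i\mathrm{Map}(b_i,x)=\mathrm{Map}(\bigoplus b_i,x)$, so Yoneda gives
$$\bigotimes_j\hom\Big(\bigoplus_ib_i,\,a_j\Big)=\bigoplus_{f:\{1,\dots,m\}\to\{1,\dots,m\}}\ \bigotimes_j\hom(b_{f(j)},a_j).$$
The map to the $\sigma$-term is the projection onto the summand $f=\sigma^{-1}$. If $f$ is not bijective, its summand is constant in some $b_i$, and multilinearization kills it. The other summands are already multilinear. ∎

## 4. The cyclic bar construction with coefficients

### Polygons and circles

Let $Q_r$ be the free category on an oriented $r$-gon, for $r\geq1$. Let $\tilde\Lambda$ be the category of these *polygons* and the functors that have positive degree on classifying spaces. The degree one functors form Connes' cyclic category $\Lambda$.

Let $\mathbb W$ be the category of oriented homotopy circles and maps of positive degree. A presheaf $Y\in\mathcal P(\mathbb W)$ is a space $Y(S^1)$ with a circle action and coherent Frobenius maps $\psi_k:Y\to Y^{hC_k}$. We write $y$ for Yoneda embeddings.

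Let $\ell:\tilde\Lambda\to\mathbb W$ send $Q$ to $|Q|$. Left Kan extension of presheaves is given by
$$(\ell_!X)(S)=\operatorname*{colim}_{(R,\ S\simeq|R|)}X(R). \tag{3}$$
To see this, consider all pairs $(Q,S\to|Q|)$. The inclusion of the pairs of degree one has a right adjoint, given by the covering polygon $Q_S=Q\times_{|Q|}S$. So (3) follows by cofinality.

The colimit in (3) is over the opposite of the paracyclic category. It is the usual realization of a cyclic space [NS, Appendix B]. In particular, presheaves on $\tilde\Lambda$ that invert degree one maps are the same as presheaves on $\mathbb W$. The cyclic bar construction is $B\mathcal C=\ell_!\mathrm{Map}(-,\mathcal C)$.

### Cycles

A *cycle* over a polygon $Q$ consists of a category $\mathcal C_v\in\mathrm{Cat}^{\rm ex}$ for each vertex $v$, and a bimodule $M_e\in\mathrm{Bim}(\mathcal C_{se},\mathcal C_{te})$ for each edge $e$.

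Exponentiable fibrations are classified by diagrams of correspondences [AF]. By (2), we may therefore regard a cycle as an exponentiable fibration $\mathsf M\to Q$ with fibres $\mathcal C_v$. Its morphism spaces over a path $\gamma$ are given by $\Omega^\infty M_\gamma$, where $M_\gamma$ is the composite of the bimodules along $\gamma$. The empty path gives $\hom$.

Since $Q$ is free, a functor $\mathsf M\to\mathsf N$ over $Q$ consists of functors $F_v$ on the fibres together with transformations
$$\Omega^\infty M_e\to\Omega^\infty N_e(F_{se}-,F_{te}-). \tag{4}$$
Let $\mathrm{Cyc}(Q)$ be the category of cycles and those functors for which all $F_v$ are polynomial.

Cycles pull back along maps of polygons. Let $\mathcal E\to\tilde\Lambda^{op}$ be the resulting cocartesian fibration. An arrow $(Q,\mathsf M)\to(Q',\mathsf N)$ is a pair
$$(u:Q'\to Q,\quad F:u^*\mathsf M\to\mathsf N).$$
Call it a *pullback arrow* if $F$ is an equivalence. Spaces of sections define a functor $\mathrm{Sec}:\mathcal E\to\mathcal S$.

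**Proposition 4.1.** *There are a functor $G:\mathcal E\to\mathcal S$ and a transformation $\mathrm{Sec}\to G$ with these properties:*

* *(a) $G$ inverts pullback arrows of degree one.*
* *(b) $G(Q,\mathsf M)\simeq\int^{(x_v)}\prod_e\Omega^\infty M_e(x_{se},x_{te})$.*
* *(c) Under (b), pullback to a covering polygon induces the diagonal map.*

*Proof.* **Step 1: an auxiliary colimit.** Put
$$g(Q,\mathsf M)=\operatorname*{colim}_{R\in(\Lambda_{/Q})^{op}}\mathrm{Sec}(R,\mathsf M|_R).$$
Let $V$ be the vertex set of $Q$. Taking fibres over vertices identifies $\Lambda_{/Q}$ with the category of $V$-tuples of finite linear orders that are not all empty. A section over $R$ consists of a chain of morphisms in each occupied $\mathcal C_v$, together with bimodule elements joining consecutive chains.

Fix all coordinates but one, and suppose one of the fixed coordinates is nonempty. The resulting augmented simplicial space is a colimit diagram, because it is the bar construction for (2). Hence the whole diagram is left Kan extended from $(\Delta^V)^{op}$. Its colimit over $(\Delta^V)^{op}$ is the coend in (b).

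Now realize all simplicial directions except the one at a vertex $v$. This shows that the degree one map $Q_1\to Q$ at $v$ induces an equivalence on $g$. By two-out-of-three,
$$g(Q',u^*\mathsf M)\xrightarrow{\ \simeq\ }g(Q,\mathsf M)\quad\text{for every $u$ of degree one.} \tag{5}$$

**Step 2: functoriality.** Let $X_{\mathsf M}(R)$ be the space of functors $R\to\mathsf M$ whose composite to $Q$ has positive degree. This is a presheaf on $\tilde\Lambda$ over $yQ$. So $\ell_!X_{\mathsf M}$ is a presheaf on $\mathbb W$ over $y|Q|$. By (3), its fibre over a point $S\to|Q|$ is $g(Q_S,\mathsf M|_{Q_S})$.

For any $u:Q'\to Q$ and $S\to|Q'|$, the map $Q'_S\to Q_S$ has degree one. Therefore (5) gives
$$\ell_!X_{u^*\mathsf M}\simeq\ell_!X_{\mathsf M}\times_{y|Q|}y|Q'|.$$
So the assignment $(\mathsf M\to Q)\mapsto(\ell_!X_{\mathsf M}\to y|Q|)$, which is functorial in commutative squares, preserves cartesian arrows. By straightening, it gives functors
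$$\mathrm{Cyc}(Q)\to\mathcal P(\mathbb W)_{/y|Q|}$$
that are natural for pullback in $Q$. They preserve terminal objects.

Define $G(Q,\mathsf M)$ to be the space of sections of $\ell_!X_{\mathsf M}\to y|Q|$. This is a functor on $\mathcal E$, and it receives a map from $\mathrm{Sec}$.

Part (a) holds because degree one maps become equivalences in $\mathbb W$. By Yoneda, $G(Q,\mathsf M)$ is the fibre over $\mathrm{id}_{|Q|}$, which is $g(Q,\mathsf M)$. This proves (b).

That identification is induced by the maps $\mathrm{Sec}(R,\mathsf M|_R)\to G(R,\mathsf M|_R)\simeq G(Q,\mathsf M)$. Pulling a section back to a cover repeats its chains and its bimodule elements. This proves (c). ∎

## 5. The construction

The *weight* of an arrow $(u,F)$ of $\mathcal E$ is $d\cdot\deg u$, where $d\ge1$ is the least integer such that all $F_v$ are $d$-excisive. Weight is submultiplicative by Lemma 2.1.

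Define a subcategory $\mathcal E^\sharp\subset\mathcal E\times(\mathbb N_{\geq1},\ge)$. It has all objects $(Q,\mathsf M,n)$. Its arrows $(Q,\mathsf M,n)\to(Q',\mathsf N,m)$ are those with
$$\mathrm{weight}\cdot m\le n.$$
Define $\mathcal B$ in the same way, but without the bimodules. The fibre of $\mathcal E^\sharp\to\mathcal B$ over $(Q,(\mathcal C_v),n)$ is $\prod_e\mathrm{Bim}(\mathcal C_{se},\mathcal C_{te})$. Call a functor on this fibre good if it is $n$-excisive in each variable.

**Proposition 5.1.** *The functor $G$ has a universal good approximation on $\mathcal E^\sharp$, written $(Q,\mathsf M,n)\mapsto P_nG(Q,\mathsf M)$. On each fibre it is computed by applying $P_n$ in any one edge variable. For fixed $n$, it inverts pullback arrows of degree one.*

*Proof.* We check the hypotheses of Lemma 2.3. Let $\beta=(u,F)$ be an arrow of $\mathcal B$ from level $n$ to level $m$, of weight $d\cdot\deg u$. By (4), $\beta_!$ exists and is given by
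$$(\beta_!\mathsf M)_{e'}=F_!M_{u(e')}.$$

Fix an edge $e$ of $Q$, and suppose it occurs $k_{e'}$ times in the path $u(e')$. Then $\sum_{e'}k_{e'}=\deg u$. By (C2) and Lemmas 2.1 and 3.1, $(\beta_!\mathsf M)_{e'}$ is $dk_{e'}$-excisive in $M_e$.

Let $E$ be $m$-excisive in each variable. By Lemma 2.1 and (C2), $E\circ\beta_!$ is excisive in $M_e$ of degree
$$\sum_{e'}mdk_{e'}=md\deg u\le n.$$
So Lemma 2.3 applies.

By Proposition 4.1(a), $G(Q,\mathsf M)\simeq G_{\mathcal C_v}(M_{e_1}\circ\dots\circ M_{e_r})$, where the composite runs once around $Q$ from $v$. Composition is exact in each variable. So applying $P_n$ in any one variable gives $(P_nG_{\mathcal C_v})(M_{e_1}\circ\dots\circ M_{e_r})$, which is already good. This proves the second claim.

If $u$ has degree one, then $M_e$ occurs exactly once in $u^*\mathsf M$. Hence $P_nG(Q,\mathsf M)$ and $P_nG(Q',u^*\mathsf M)$ are both the $n$-excisive approximation of $G$ in the variable $M_e$. The map between them is a map under $G$, so it is an equivalence. ∎

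Let $\hat G$ be the right Kan extension of this functor along $\mathcal E^\sharp\to\mathcal E$. Then
$$\hat G(x)=\lim_nP_nG(x).$$
Indeed, the tower $(x,n)_n$ is initial in the comma category that computes the Kan extension. This is because an arrow $f:x\to x'$ lifts to $(x,n)\to(x',m)$ precisely when $n\ge m\cdot\mathrm{weight}(f)$, and then it lifts uniquely.

The *constant cycles* $Q\times\mathcal C$, in which every bimodule is $\hom$, define a functor $\tilde\Lambda^{op}\times\mathrm{Cat}^{\rm poly}\to\mathcal E$. The restriction of $\hat G$ inverts degree one maps of polygons. It therefore defines a functor
$$\mathbf T:\mathrm{Cat}^{\rm poly}\to\mathcal P(\mathbb W).$$

**Definition.** Put $\mathbf{TR}(\mathcal C)=\mathbf T(\mathcal C)(S^1)$ and $\mathbf{TC}(\mathcal C)=\lim_{\mathbb W^{op}}\mathbf T(\mathcal C)$.

The map $\mathrm{Sec}\to\hat G$ induces $\chi:B\to\mathbf T$. Restricting it to constant sections gives a natural map $\iota\mathcal C\to\mathbf{TC}(\mathcal C)$, where $\iota\mathcal C$ is the space of objects.

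## 6. Comparison with TR and TC

### 6.1 THH and its Frobenius

Let $\mathcal E_1\subset\mathcal E$ consist of the arrows with $\deg u=1$ and all $F_v$ exact. By the degree count above, Lemma 2.3 applies on $\mathcal E_1$ in two ways. "Good" may mean exact in each variable, or $n$-excisive in each variable for a fixed $n$.

Let $H:\mathcal E_1\to\mathrm{Sp}$ be the multilinearization of $\Sigma^\infty_+G$. Then
$$H(Q,\mathsf M)=\int^{(x_v)}\bigotimes_eM_e(x_{se},x_{te}).$$
As in Proposition 5.1, $H$ inverts pullback arrows.

The $p$-fold covers of a polygon form a groupoid $BC_p$, compatibly with degree one pullback. Write $H^{(p)}$ for the value of $H$ on such a cover, and similarly for other functors. Then $(H^{(p)})^{tC_p}$ is a functor on $\mathcal E_1$. It is exact in each variable, because the mixed terms are induced from the trivial group; this is the argument of [NS, III.1.1]. Hence the composite
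$$\Sigma^\infty_+G\xrightarrow{\psi_p}(\Sigma^\infty_+G^{(p)})^{hC_p}\to(H^{(p)})^{tC_p}$$
extends uniquely to a map
$$\varphi_p:H\to(H^{(p)})^{tC_p}.$$
On constant cycles, $H$ is a local system on $|\Lambda|=BS^1$, and the maps $\varphi_p$ make it a cyclotomic spectrum.

This is the usual cyclotomic spectrum $\mathrm{THH}(\mathcal C)$. To see this, recall that the usual one [NS, §III.2; AMR] is the realization, on constant cycles, of
$$Z(Q,\mathsf M)=\operatorname*{colim}_{(x_v)\in\prod\iota\mathcal C_v}\ \bigotimes_eM_e(x_{se},x_{te}).$$
Its Frobenius comes from the Tate diagonal $Z\to(Z^{(p)})^{tC_p}$, which extends the diagonal of spaces [NS, §IV.3].

The functor $Z$ is the multilinearization of $\Sigma^\infty_+\mathrm{Sec}$. So $\mathrm{Sec}\to G$ induces a map $Z\to H$. By Lemma 2.3, it commutes with the Frobenius maps because it does so on $\mathrm{Sec}$. It becomes an equivalence after realization. Indeed, with coefficients in one bimodule both sides preserve colimits, and on $\hom(-,a)\otimes\hom(b,-)$ the map is the identity of $\hom(b,a)$.

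### 6.2 The comparison map

The map $G\to\Omega^\infty H$ extends uniquely to $\tau:P_1G\to\Omega^\infty H$ on $\mathcal E_1$. A $p$-fold cover has weight $p$, so we obtain two transformations
$$\varphi_p\circ\tau,\quad \mathrm{can}\circ\tau^{hC_p}\circ\psi_p\ :\ P_pG\longrightarrow\Omega^\infty(H^{(p)})^{tC_p}.$$
Their restrictions to $G$ are identified by the definition of $\varphi_p$. Their target is $p$-excisive in each variable. By Lemma 2.3, the identification extends uniquely to a homotopy $\eta_p$ between them.

For $Y\in\mathcal P(\mathbb W)$, the maps $\psi_p$ make $\Sigma^\infty_+Y$ a cyclotomic spectrum. A map of cyclotomic spectra consists of a circle-equivariant map and one equivariant homotopy for each prime [NS, §II.1]. So $\tau$ and the $\eta_p$ give a cyclotomic map
$$\Sigma^\infty_+\mathbf T(\mathcal C)\to\mathrm{THH}(\mathcal C), \tag{6}$$
natural in exact functors.

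The functor $\Sigma^\infty_+:\mathcal P(\mathbb W)\to\mathrm{CycSp}$ preserves colimits, so it has a right adjoint $\mathcal R$. It sends the point to the cyclotomic sphere, and therefore
$$\lim_{\mathbb W^{op}}\mathcal RX=\Omega^\infty\mathrm{TC}(X).$$
The presheaf $yS^1$ has underlying circle space $\coprod_kS^1/C_k$. So the equalizer formula for cyclotomic mapping spaces gives
$$(\mathcal RX)(S^1)=\Omega^\infty\mathrm{TR}(X),$$
with TR as in (1). This is the description of TR and its Frobenius maps in [Mc].

Explicitly, the adjoint of a cyclotomic map $\tau:\Sigma^\infty_+Y\to X$ sends $z$ to $(\tau\psi_kz)_k$. The equalizing homotopies are those of $\tau$, evaluated at the points $\psi_kz$.

The adjoint of (6) is a map in $\mathcal P(\mathbb W)$,
$$\theta:\mathbf T(\mathcal C)\to\mathcal R\,\mathrm{THH}(\mathcal C).$$

The same recipe works with coefficients and at finite level. Put
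$$H_k(M)=H(Q_k;M,\dots,M)=\mathrm{THH}(\mathcal C;M^{\circ k}),$$
with its $C_k$-action. Define $\mathrm{TR}^{\le n}(\mathcal C;M)$ to be
$$t_n(M)=\mathrm{Eq}\Big(\prod_{k\le n}H_k(M)^{hC_k}\rightrightarrows\prod_{pk\le n}(H_{pk}(M)^{tC_p})^{hC_k}\Big).$$
Consider the composites
$$P_nG_{\mathcal C}(M)\xrightarrow{\psi_k}P_{\lfloor n/k\rfloor}G(Q_k;M,\dots,M)^{hC_k}\xrightarrow{\tau}\Omega^\infty H_k(M)^{hC_k}.$$
If $pk\le n$, then $\lfloor n/k\rfloor\ge p$, and $\eta_p$ evaluated on $Q_k$ supplies the equalizing homotopy. We obtain maps
$$\theta_n:P_nG_{\mathcal C}(M)\to\Omega^\infty t_n(M),$$
natural in $M$ and compatible in $n$. For $M=\hom$, their limit is the underlying map of $\theta$.

### 6.3 Proof of Theorem B

We show that $\theta_n$ is an equivalence when $H_1(M),\dots,H_n(M)$ are bounded below. For finite spectra $X$, put
$$\gamma(X)=G_{\mathcal C}(X\otimes M),\qquad h(X)=t_n(X\otimes M).$$
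Both functors are reduced; for $\gamma$, this is because $\mathcal C$ is weakly contractible.

Write $M_i=X_i\otimes M$. For a cyclic order $c=(i_1\cdots i_k)$, write $H(M_c)=H(Q_k;M_{i_1},\dots,M_{i_k})$.

**Step 1: the derivatives of $h$.** For a bounded below spectrum $Y$ with $C_k$-action,
$$Y^{tC_k}\simeq\prod_{p\mid k}(Y^{tC_p})^{h(C_k/C_p)}.$$
For prime powers this is [NS, II.4.1]. In general, [NS, I.2.6] reduces it to Eilenberg–Mac Lane spectra. There it follows from the prime power case and the primary decomposition of Tate cohomology.

Consequently, on the bimodules $X\otimes M$, the fibre of $t_k\to t_{k-1}$ is $(H_k)_{hC_k}$. This functor is $k$-homogeneous. So $h$ is $n$-excisive. Moreover, there is a constant $c_0$ such that $h$ takes $r$-connective spectra to $(r-c_0)$-connective spectra for all $r\ge0$.

The $k$-th *ghost map* $t_n\to t_k\to H_k$ restricts on the $k$-th layer to the transfer $(H_k)_{hC_k}\to H_k$. For $|I|=k$, the derivative $\partial_IH_k$ is a sum indexed by the linear orders of $I$, and $C_k$ permutes these freely. Choose one linear order in each orbit. For $k\le n$, the ghost map then gives an equivalence
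$$\partial_Ih\simeq\bigoplus_{c\text{ cyclic order on }I}H(M_c). \tag{7}$$

**Step 2: the derivatives of $\Sigma^\infty\Omega^\infty h$.** Let $\pi$ be a partition of $\{1,\dots,m\}$. The diagonal and the counit give a map $\Sigma^\infty\Omega^\infty h\to h^{\otimes\pi}$. In each factor, project onto the variables of the corresponding block. We claim that the resulting map
$$\partial_m(\Sigma^\infty\Omega^\infty h)\to\bigoplus_\pi\bigotimes_{I\in\pi}\partial_Ih \tag{8}$$
is an equivalence.

Let $\Pi_j=P_j(\Sigma^\infty\Omega^\infty)$. This tower has layers $(Y^{\otimes j})_{h\Sigma_j}$ and converges on connected spectra [AK]. The $j$-fold diagonal factors through $\Pi_j$. On the $j$-th layer it is the transfer to $Y^{\otimes j}$, as one sees by applying $\partial_j$.

For large $r$ and $r$-connective $X$, the fibre of $\Sigma^\infty\Omega^\infty h(X)\to\Pi_mh(X)$ is at least $((m+1)(r-c_0)-1)$-connective. By the formula in (C4), $\partial_m$ kills this fibre. So we may replace the source of (8) by $\partial_m(\Pi_mh)$.

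Expand $h(\bigoplus X_i)$ as a sum of cross effects. A tensor product of two functors that are reduced in the same variable has zero linearization in that variable. Hence
$$\partial_m(h^{\otimes j})=\bigoplus_{f:\{1,\dots,m\}\twoheadrightarrow\{1,\dots,j\}}\ \bigotimes_{a=1}^j\partial_{f^{-1}(a)}h.$$
The group $\Sigma_j$ acts freely on these surjections, and the orbits are the partitions with $j$ blocks. So $\partial_m$ of the $j$-th layer maps by an equivalence to the summands of (8) with $|\pi|=j$. The components with $|\pi|<j$ factor through $\Pi_{j-1}h$. Induction on $j$ proves the claim.

**Step 3: comparison.** A partition with a cyclic order on each block is the same as a permutation. So for $m\le n$, (7) and (8) give
$$\partial_m(\Sigma^\infty\Omega^\infty h)\simeq\bigoplus_{\sigma\in\Sigma_m}\ \bigotimes_{c\text{ cycle of }\sigma}H(M_c)=\bigoplus_\sigma\int^{x_1,\dots,x_m}\bigotimes_iM_i(x_i,x_{\sigma i}).$$
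On the other hand,
$$\Sigma^\infty_+G_{\mathcal C}\Big(\bigoplus_i M_i\Big)=\int^x\bigotimes_i\Sigma^\infty_+\Omega^\infty M_i(x,x),$$
and therefore
$$\partial_m(\Sigma^\infty\gamma)=\int^x\bigotimes_iM_i(x,x).$$

The map (8) is defined by diagonals. By Proposition 4.1(c), the ghost maps restricted to $G$ are also induced by diagonals. So the map that $\gamma\to\Omega^\infty h$ induces on $\partial_m\Sigma^\infty$ is the map of Lemma 3.2. It is thus an equivalence for all $m\le n$.

By (C4) and Lemma 2.2, $\gamma\to\Omega^\infty h$ is a $P_n$-equivalence. Its target is $n$-excisive. Evaluating at the sphere spectrum and using (C1) shows that $\theta_n$ is an equivalence. ∎

## 7. Proof of Theorem A

**Identification.** For $M=\hom$, every $H_k(M)$ is $\mathrm{THH}(\mathcal C)$. So Theorem B shows that $\theta$ is an equivalence in $\mathcal P(\mathbb W)$ whenever $\mathcal C$ is bounded. Evaluating at $S^1$, and taking the limit over $\mathbb W^{op}$, gives
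$$\mathbf{TR}(\mathcal C)\simeq\Omega^\infty\mathrm{TR}(\mathcal C),\qquad\mathbf{TC}(\mathcal C)\simeq\Omega^\infty\mathrm{TC}(\mathcal C),$$
naturally in exact functors. Part 2 holds by construction.

**Finite levels.** The maps in part 3 are induced by the arrows
$$(Q_1,Q_1\times\mathcal C,dn)\to(Q_1,Q_1\times\mathcal D,n)$$
of $\mathcal E^\sharp$. They send $\chi(f)$ to $\chi(Ff)$ by naturality of $\mathrm{Sec}\to P_nG$.

For optimality, take the derived exterior power $\Lambda^d$ on $\mathrm{Perf}(\mathbb Q)$. Here $\pi_0\mathrm{TR}^{\le m}=\mathbb Q^m$ and $\chi(f)=(\operatorname{tr}f^k)_{k\le m}$. Let $f$ cyclically permute a basis of $\mathbb Q^{dn}$. Then $\chi(f)=\chi(0)$ at level $dn-1$. But $\det(1-tf^n)=(1-t^d)^n$, so $\operatorname{tr}(\Lambda^df)^n=\pm n\ne0$. Hence no map from level $dn-1$ has the required property.

**The trace.** We use the universal property established in [BGMN, §3], with the usual cardinal bound on the categories. It says that $K$ is initial among the finite-product-preserving functors $\mathrm{Cat}^{\rm poly}\to\mathcal S$ under $\iota$ whose restriction to $\mathrm{Cat}^{\rm ex}$ is additive. Here *additive* means grouplike and inverting universal $K$-equivalences. The latter are the exact functors that have an inverse up to equality in $K_0$ of the categories of exact functors. The restriction of $K$ has the corresponding universal property on $\mathrm{Cat}^{\rm ex}$ [BGT].

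We verify these conditions for $\mathbf{TC}$. We have
$$G_{\mathcal C\times\mathcal D}(X\otimes\hom)=G_{\mathcal C}(X\otimes\hom)\times G_{\mathcal D}(X\otimes\hom).$$
By (C1), $\mathbf T$ and $\mathbf{TC}$ therefore preserve finite products.

For any $\mathcal C$, bounded or not, Lemma 3.2 identifies the $m$-th derivative of $X\mapsto\Sigma^\infty G_{\mathcal C}(X\otimes\hom)$ with
$$X_1\otimes\dots\otimes X_m\otimes\bigoplus_{\sigma\in\Sigma_m}\mathrm{THH}(\mathcal C)^{\otimes\,\mathrm{cycles}(\sigma)}.$$
By Lemma 2.2, every exact functor that is a THH-equivalence is a $\mathbf T$-equivalence. This applies to universal $K$-equivalences. It also applies to the shear functor $(x,x')\mapsto(x,x\oplus x')$, so $\mathbf{TC}$ is grouplike.

Thus $\mathbf{TC}$ is additive, and $\iota\to\mathbf{TC}$ extends uniquely to a transformation $K\to\mathbf{TC}$ on $\mathrm{Cat}^{\rm poly}$.

It remains to identify the composite $K\to\mathbf{TC}\to\Omega^\infty\mathrm{TC}$ on $\mathrm{Cat}^{\rm ex}$. There $\iota$ is corepresented by $\mathrm{Perf}(\mathbb S)$, so the composite is determined by the image of the object $\mathbb S$. By (6), this image is the cyclotomic map
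$$\mathbb S=\Sigma^\infty_+B(*)\to\Sigma^\infty_+B\,\mathrm{Perf}(\mathbb S)\to\mathrm{THH}(\mathbb S),$$
which is the unit. The cyclotomic trace also sends $\mathbb S$ to the unit, so the two transformations agree. ∎

## 8. Consequences

All categories in this section are bounded. We write $F_*$ for the map induced on $\Omega^\infty\mathrm{TC}$ or $\Omega^\infty\mathrm{TR}$.

**Proposition 8.1.**

* *(a) A cofibre sequence $F'\to F\to F''$ of polynomial functors gives $F_*\simeq F'_*+F''_*$.*
* *(b) If $F$ is $d$-excisive, then $\pi_0F_*$ is a polynomial map of degree at most $d$.*
* *(c) The quadratic functor $\mathcal C\times\mathcal D\to\mathcal C\otimes\mathcal D$ induces the usual external product.*

*Parts (a) and (b) also hold for the finite level maps of Theorem A.*

*Proof.* (a) The sequence is a polynomial functor $\mathcal C\to\mathrm{Fun}(\Delta^1,\mathcal D)$. Apply additivity to the exact functors source, target and cofibre.

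(b) The functors $F(\bigoplus_{i\in I}x_i)$ on $\mathcal C^{d+1}$ form a cartesian cube. By (a), the alternating sum of the induced maps vanishes.

(c) We compare two cyclotomic maps $\Sigma^\infty_+(\mathbf T\mathcal C\times\mathbf T\mathcal D)\to\mathrm{THH}(\mathcal C\otimes\mathcal D)$. One is $\otimes_*$ followed by (6). The other is the tensor product of the maps (6), followed by the Künneth map.

Both are defined for pairs of cycles $\mathsf M,\mathsf N$ over a common polygon, with $\mathsf M\otimes\mathsf N$ formed on vertices and edges. Each consists of a transformation to $H(\mathsf M\otimes\mathsf N)$ and, for each $p$, a homotopy with target $H^{(p)}(\mathsf M\otimes\mathsf N)^{tC_p}$. These targets are exact in each bimodule variable.

Each of these data is defined on a finite stage $P_nG\times P_nG$, which is the fibrewise approximation of $G\times G$. By Lemma 2.3 for pairs of cycles, the data are determined by their restrictions to $G\times G$. There they agree, because the Künneth map, with its Frobenius compatibility, is the linearization of $G(\mathsf M)\times G(\mathsf N)\to G(\mathsf M\otimes\mathsf N)$. ∎

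### Witt vectors

For any ring $A$, the group $W_n(A)=\pi_0\mathrm{TR}^{\le n}(A)$ is the group of big Witt vectors of length $n$ [HM, DKNP].

For commutative $A$ it is $(1+tA[[t]])/(1+t^{n+1}A[[t]])$. We normalize so that the Teichmüller element of $a$ is $1-at$. Then $\chi(f)=\det(1-tf)$. Indeed, both sides have ghost components $\operatorname{tr}f^k$, and it suffices to compare them on a generic matrix over a torsion-free ring.

Let $\mathrm{Proj}(A)$ be the category of finitely generated projective modules. By [BGMN, §2], restriction identifies $d$-excisive functors $\mathrm{Perf}(A)\to\mathcal D$ with functors $\mathrm{Proj}(A)\to\mathcal D$ whose $(d+1)$-st cross effect vanishes. Theorem A therefore gives the following.

**Corollary 8.2.** *Let $A,A'$ be associative rings. Every functor $F:\mathrm{Proj}(A)\to\mathrm{Proj}(A')$ of degree at most $d$ induces polynomial maps $W_{dn}(A)\to W_n(A')$ of degree at most $d$, compatibly with composition. For commutative rings these maps are characterized by*
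$$\det(1-tf)\longmapsto\det(1-tFf).$$

The characterization holds because companion matrices realize every truncated Witt vector. For $F(P)=P^{\otimes_{\mathbb Z}d}$ we obtain the external power $W(A)\to W(A^{\otimes d})$. This is the map from which [DMP] build their functoriality.

### Exterior powers

**Corollary 8.3.** *For every commutative ring $A$, exterior powers induce operations $\lambda^k$ on $\mathrm{TC}_i(A)$, for $k\geq 1$ and $i\ge0$, that commute with the cyclotomic trace. They make $\mathrm{TC}_0(A)$ a $\lambda$-ring.*

*Proof.* The first claim is Theorem A applied to $\Lambda^k$. By Proposition 8.1, identities in the Grothendieck ring of polynomial functors give identities between the operations.

The sum axiom follows from the decomposition of $\Lambda^k(P\oplus P')$. The Grothendieck ring of strict polynomial functors over $\mathbb Z$ is the ring of symmetric functions [HKT], which gives the axiom for $\lambda^k\lambda^l$. Together with the Cauchy filtration of $\Lambda^k(P\otimes P')$ [ABW], it also gives the product axiom. Finally, $\lambda^k(1)=0$ for $k>1$ by naturality of the trace. ∎

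### Norms

Elmanto and Haugseng [EH] encode restrictions, transfers and multiplicative norms as product-preserving functors from categories of bispans to $\mathrm{Cat}^{\rm poly}$. Norms of perfect complexes along finite étale maps are an example. Composing with Theorem A gives the following.

**Corollary 8.4.** *For any such functor with bounded values, $K\to\Omega^\infty\mathrm{TC}\to\Omega^\infty\mathrm{TR}$ are maps of coherent, space-valued Tambara functors. There is no restriction on the degrees of the norms.*

### Polynomial laws do not act on higher homotopy

**Proposition 8.5.** *The functor $A\mapsto\Omega^\infty\mathrm{TR}(A)$ has no extension to multiplicative polynomial laws, even up to homotopy, in which the law $A\to A\otimes A$, $a\mapsto a\otimes a$, acts by the external square.*

*Proof.* Take $A=\mathbb Q[x,y]$. The law factors through the subring $R=(A\otimes A)^{\Sigma_2}$.

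On $\pi_2$ at the base point $1$, the external square is $\omega\mapsto\omega\otimes1+1\otimes\omega$. The Tate terms in (1) vanish for $\mathbb Q$-algebras, so $\mathrm{TR}_2(A)\to\mathrm{HH}_2(A)=\Omega^2_A$ is onto. An extension would therefore put the form
$$dx_1\wedge dy_1+dx_2\wedge dy_2$$
in the image of $\mathrm{HH}_2(R)\to\Omega^2_{A\otimes A}$.

That image consists of sums of forms $r_0\,dr_1\wedge dr_2$ with $r_i\in R$. At the origin, each of these is a multiple of $d(x_1+x_2)\wedge d(y_1+y_2)$. The displayed form is not. ∎

## References

* [ABW] K. Akin, D. Buchsbaum, J. Weyman, *Schur functors and Schur complexes*.
* [AF] D. Ayala, J. Francis, *Fibrations of ∞-categories*.
* [AK] S. Ahearn, N. Kuhn, *Product and other fine structure in polynomial resolutions of mapping spaces*.
* [AMR] D. Ayala, A. Mazel-Gee, N. Rozenblyum, *The geometry of the cyclotomic trace*.
* [BGMN] C. Barwick, S. Glasman, A. Mathew, T. Nikolaus, *K-theory and polynomial functors*.
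* [BGT] A. Blumberg, D. Gepner, G. Tabuada, *A universal characterization of higher algebraic K-theory*.
* [DKNP] E. Dotto, A. Krause, T. Nikolaus, I. Patchkoria, *Witt vectors with coefficients and TR*.
* [DMP] E. Dotto, K. Moi, I. Patchkoria, *Witt vectors, polynomial maps, and real topological Hochschild homology*.
* [EH] E. Elmanto, R. Haugseng, *On distributivity in higher algebra I: the universal property of bispans*.
* [G] T. Goodwillie, *Calculus II* and *Calculus III*.
* [HA] J. Lurie, *Higher Algebra*.
* [HKT] T. Harris, B. Köck, L. Taelman, *Exterior power operations on higher K-groups via binary complexes*.
* [HM] L. Hesselholt, I. Madsen, *On the K-theory of finite algebras over Witt vectors of perfect fields*.
* [HNS] Y. Harpaz, T. Nikolaus, V. Saunier, *Trace methods for stable categories I*.
* [LM] A. Lindenstrauss, R. McCarthy, *On the Taylor tower of relative K-theory*.
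* [Mc] J. McCandless, *On curves in K-theory and TR*.
* [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*.
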